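# Asymptotic completeness in gapped quantum spin chains: a theorem at all energies and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yarotsky constructed many-particle scattering states for weak perturbations of non-interacting gapped lattice systems. We ask whether these states span the Hilbert space. We prove that they do, at all energies and particle numbers, for the XX chain and its multi-species versions with any weak finite-range interaction satisfying a null condition. The class contains all weak interactions among three or more particles, and it contains models with particle production. We also prove that completeness fails in general in Yarotsky's class, even when all bound states are counted as particles. In an explicit chain, three incoming particles are captured with probability one and never emerge in any scattering channel. In the same chain the asymptotic velocity does not exist.

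## 1. Previous results

Yarotsky [1], extending work of Malyshev, constructed quasi-particles and isometric wave operators for weak perturbations of non-interacting gapped lattice systems. Bachmann, Dybalski and Naaijkens [2] extended the construction to general gapped spin systems with suitable mass shells. The remaining question is *asymptotic completeness*: is every state a scattering state?

For non-relativistic particles with short-range forces, completeness is a theorem of Sigal–Soffer and Graf [3]. Their proofs use the quadratic dispersion relation. Outside that setting, the best results known to me are the following.

* Two-particle completeness on the lattice is due to Graf–Schenker and Auil–Barata [4].
* Two- and three-particle completeness hold in weakly coupled $P(\phi)_2$ models [5]. Breeling and Soffer [6] treat a dispersive three-body system at negative energies.
* Completeness at all energies holds in certain integrable models [7], which have no particle production.
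* The weak-coupling theorem of Iorio and O'Carroll [8] requires a coupling that shrinks as the particle number grows.
* Completeness on a full Fock space was proved by Botvich–Malyshev and Dereziński–Gérard [9]. To my knowledge, results of this kind require an interaction that is spatially localized or mediated by a single impurity.

Dybalski [10] writes that completeness for lattice systems "appears to be an open problem beyond the two body scattering". Kruse [11] records it as open for $N\ge3$ particles with non-quadratic dispersion. Both authors prove partial results on the related problem of strong convergence of particle counters. The known failures of completeness come from long-range forces [12], charged sectors, or too many local degrees of freedom (see [11]).

To my knowledge, Theorem 1 below is the first proof of completeness at all energies for a translation-invariant spin system with particle production. Theorems 2 and 3 answer the general completeness and counter-convergence questions for gapped spin systems in the negative.

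## 2. Setting and results

Each site of $\mathbb Z$ carries $\mathbb C^{q+1}$. The state $|0\rangle$ is empty, and $|a\rangle$ is a particle of species $a\in\{1,\dots,q\}$. The Hilbert space $\mathcal H$ has the configurations with finitely many particles as an orthonormal basis. Let $\Omega$ be the empty configuration and $N$ the particle number.

We number particles **from the right**, so that $x_1>\dots>x_N$. Their species form a *word* $w$, and
$$\mathcal H=\bigoplus_w\mathcal H_w,\qquad \mathcal H_w=\ell^2\{x_1>\dots>x_N\}.$$
The Hamiltonian is
$$H=M+\varepsilon\Phi,\qquad M=\sum_{x,a}\mu_a n^a_x,\qquad 1\le\mu_1<\dots<\mu_q<2 .$$
Here $n_x^a$ projects onto $|a\rangle$ at $x$, and $\Phi$ has finite range. In all our models $\Phi\Omega=0$, and $\Phi$ acts on a single particle of species $a$ by a non-constant dispersion relation $\omega_a(p)$. For translation-invariant $\Phi$ and small $\varepsilon>0$, the hypotheses of [1] hold for every species, and $\mathcal H$ is the ground state representation.

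For a word $w$ put $v_j=\omega_{w_j}'(p_j)$ and
$$O_w^+=\{v_1>\dots>v_N\},\qquad O_w^-=\{v_1<\dots<v_N\}.$$
These are subsets of $\mathbb T^N$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $H^f_w=\sum_j(\mu_{w_j}+\varepsilon\omega_{w_j}(p_j))$ on $\ell^2(\mathbb Z^N)$, and let $J$ restrict functions to $x_1>\dots>x_N$. By non-stationary phase and Cook's method, the limits
$$W^\pm\varphi=\lim_{t\to\pm\infty}e^{itH}Je^{-itH_w^f}\varphi,\qquad \hat\varphi\in L^2(O_w^\pm),$$
exist and are isometric. Packets with any other strict order of velocities satisfy $Je^{-itH^f_w}\varphi\to0$.

Ordering particles by velocity identifies $\bigoplus_wL^2(O_w^\pm)$ with the bosonic Fock space. Under this identification, $W^\pm$ are the wave operators of [1], with all species included.

### Completeness

Let $K$ be nearest-neighbour hopping to empty sites:
$$K=\sum_{x,a}\big(|a0\rangle\langle0a|+|0a\rangle\langle a0|\big)_{x,x+1}.$$
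For $q=1$ this is the XX chain. Fix $\ell\ge3$ and put $I_x=\{x,\dots,x+\ell-1\}$.

**Definition.** A self-adjoint operator $V_x$ on the sites of $I_x$ is *null* if it annihilates

1. all configurations of $I_x$ with at most one particle, and
2. the two-particle states of total momentum $\pi$,
$$\sum_{y:\ y,\,y+r\in I_x}(-1)^y\,|a\text{ at }y,\ b\text{ at }y+r\rangle,\qquad 1\le r<\ell,\quad 1\le a,b\le q.$$

For $q=1$ these states span $2\ell$ of the $2^\ell$ local dimensions, and $V_x$ is arbitrary on their orthogonal complement. It need not conserve the particle number. A simple example is $\lambda n_xn_{x+1}n_{x+2}$. The momentum $\pi$ is special because two particles with that total momentum always have equal velocities.

**Theorem 1.** *There is $\lambda_\ell>0$, depending only on $\ell$, with the following property. Let $V=\sum_xV_x$, where each $V_x$ is null and $\|V_x\|\le\lambda_\ell$. Let $0<\varepsilon\le\frac14$ and $H=M+\varepsilon(K+V)$. Then $W^+$ and $W^-$ are unitary onto $\mathcal H$.*

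In particular, the scattering matrix is unitary and there are no many-particle bound states. Translation invariance of $V$ is allowed but not needed. Section 3.6 gives an example with particle production.

The null condition cannot simply be dropped. For $q=1$, the interaction $\lambda n_xn_{x+1}$ binds pairs near total momentum $\pi$ for every $\lambda\neq0$.

### Incompleteness

Call a translation-invariant finite-range $\Phi$ *order-preserving* if each local term annihilates the empty configuration of its interval and preserves the word in that interval. Every $\mathcal H_w$ is then invariant.

A meaningful counterexample must allow for bound states. Decompose $H|_{\mathcal H_w}$ over the total momentum, and let $\mathcal B_w$ be the direct integral of the pure point subspaces of the fibres. It contains every stable particle with word $w$, whether elementary or composite, isolated or embedded in the continuum.

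For a splitting $w=w^1\cdots w^k$ into consecutive subwords, let $J:\bigotimes_m\mathcal H_{w^m}\to\mathcal H_w$ restrict to configurations whose clusters lie in that order. Let $\mathcal H^{\rm out}$ be the closed span of $\Omega$ and all limits
$$\lim_{t\to+\infty}e^{itH}J\,(e^{-itH}\otimes\dots\otimes e^{-itH})\varphi,\qquad\varphi\in\textstyle\bigotimes_m\mathcal B_{w^m},\tag{1}$$
that exist. These are the outgoing states of all channels.

Take $q=3$ and
$$\omega_1(p)=-\tfrac38\cos2p,\qquad\omega_2(p)=-\cos p,\qquad\omega_3(p)=-\tfrac18\cos2p.\tag{2}$$
Let $\Phi_*$ consist only of the corresponding hops, where a hop is forbidden if it lands on or jumps over another particle. This three-site interaction is real and reflection invariant.

**Theorem 2.** *There is a $C^1$-neighbourhood of the dispersions (2) such that, for every order-preserving $\Phi$ with dispersions in it and every $\varepsilon>0$, the range of $W^-$ contains an infinite-dimensional invariant subspace of $\mathcal H_{123}$ orthogonal to $\mathcal H^{\rm out}$.*

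*For $\Phi=\Phi_*$ there is a non-empty open set $U\subset O^-_{123}$ with $W^-L^2(U)\perp\mathcal H^{\rm out}$.*

Thus both completeness and unitarity of the multichannel scattering matrix fail. The many-body terms of $\Phi$ may have any strength and any finite range.

**Theorem 3.** *For $\Phi=\Phi_*$ there are a species $a$, a function $f\in C_c^\infty(\mathbb R)$ and a vector $\psi\in\mathcal H_{123}$ such that*
$$e^{itH}\sum_xf(x/t)\,n_x^a\;e^{-itH}\psi$$
*has no norm limit as $t\to\infty$. In particular, the asymptotic velocity does not exist.*

## 3. Proof of Theorem 1

We use the Putnam–Kato method of positive commutators [13], as Lavine did for repulsive potentials [14]. Our observable is related to interaction Morawetz functionals [15].

The new point is to give the $j$-th particle from the right the weight $2^{-j}$. The observable is then bounded on the whole Fock space. Moreover, the gain from a collision and the error caused by $V$ at the same place carry the same weight. This makes the smallness condition independent of $N$.

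In this section $C$ denotes constants depending only on $\ell$, and $\lambda=\sup_x\|V_x\|\le1/\ell$. Inner products are antilinear in the first entry, and $\operatorname{Im}A=(A-A^*)/2i$.

### 3.1 Energy controls particle number

Let $Q_x$ be the local projection onto the orthogonal complement of the states in the Definition. Then $V_x=Q_xV_xQ_x$, and $Q_x$ commutes with the number of particles in $I_x$.

Within one residue class of $x$ modulo $\ell$, all $V_x$ and $Q_x$ commute. For such a class,
$$\Big(\sum V_x\Big)^2\le\lambda^2\Big(\sum Q_x\Big)^2\le\lambda^2N^2.$$
Hence $\|V\psi\|\le\|N\psi\|$. Also $\|K\psi\|\le2\|N\psi\|$ and $\|N\psi\|\le\|M\psi\|$. By the Kato–Rellich theorem, $H$ is self-adjoint on $D(N)$, and
$$\|N\psi\|\le4\|H\psi\|.\tag{3}$$

### 3.2 Gap variables

Fix a word of length $N\ge1$. Put $r_j=x_j-x_{j+1}\ge1$ for $1\le j<N$, and $r_0=r_N=\infty$. Use the coordinates $(x_1,r_1,\dots,r_{N-1})$.

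For $1\le j<N$, let $T_j$ be the isometry that raises $r_j$ by one. Let $T_0$ be the unitary that lowers $x_1$ by one, and let $T_N=1$. Operators with different indices commute with each other and with each other's adjoints. Put
$$b_j=[T_j^*,T_j]=\mathbf 1(r_j=1).$$
Terms containing $b_0=b_N=0$ are omitted below.

The operator $S_j=T_{j-1}^*T_j$ moves particle $j$ one step to the right, and $K=\sum_j(S_j+S_j^*)$. For $1\le j<N$ put $B_j=T_{j-1}+T_{j+1}$. Then
$$K=K_j'+B_j^*T_j+B_jT_j^*,\tag{4}$$
where $K'_j$ does not involve $T_j$.

The operator $U_j=T_{j-1}^*T_{j+1}$ slides the pair $(j,j+1)$ one step to the right, and $B_j^*B_j=2+U_j+U_j^*$. Fix $r_j$ and all other particles. Let $\psi_y$ be the value of $\psi$ when the pair is at position $y$, extended by zero beyond the positions available between its neighbours. Then
$$\|B_j\psi\|^2=\sum_{\text{fixed data}}\ \sum_{y\in\mathbb Z}|\psi_y+\psi_{y+1}|^2.\tag{5}$$
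The discrete Hardy inequality states that $\sum_{n\ge1}|f_n|^2/n^2\le4\sum_{n\ge0}|f_{n+1}-f_n|^2$ if $f_0=0$. Applied to $(-1)^y\psi_y$, it gives
$$\|b_{j\pm1}\psi\|\le\|r_{j\pm1}^{-1}\psi\|\le2\|B_j\psi\|.\tag{6}$$

Define
$$G_j=B_j\mathbf 1(r_j\le\ell),\qquad X_j=\operatorname{Im}\Big(\frac1{r_j+1}T_j^*B_j\Big)=\operatorname{Im}\Big(\frac1{r_j+1}(S_j^*+S_{j+1})\Big).$$
We extend all these operators to $\mathcal H$, setting $B_j,G_j,X_j$ to zero when $N\le j$ and $S_j$ to zero when $N<j$. Finally, put
$$\Pi=\sum_{j\ge1}2^{-j}\,(4\operatorname{Im}S_j+X_j),\qquad \mathcal D(\psi)=\sum_{j\ge1}2^{-j}\|G_j\psi\|^2 .$$
The operator $\Pi$ is self-adjoint, commutes with $M$, and satisfies $\|\Pi\|\le5$.

### 3.3 The free commutator

**Lemma 1.** $\langle\psi,i[K,\Pi]\psi\rangle\ge(\ell+1)^{-4}\mathcal D(\psi)$ *for $\psi\in D(N)$.*

*Proof.* We may fix the word. By (4), $[K,T_j]=b_jB_j$. Therefore
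$$[K,S_j]=b_j(1+U_j)-b_{j-1}(1+U_{j-1}).$$
With $F_j=b_jB_j^*B_j$, this gives $i[K,\operatorname{Im}S_j]=\frac12(F_j-F_{j-1})$. Summing,
$$i[K,\Pi]=\sum_{j=1}^{N-1}2^{-j}\big(F_j+i[K,X_j]\big).\tag{7}$$

Fix $j$ and write $B=B_j$ and $K'=K'_j$. Let $u_s$ be the restriction of $\psi$ to $r_j=s$, regarded as a function of the other coordinates, and let $u_0=0$. Then
$$(K\psi)_s=K'u_s+B^*u_{s-1}+Bu_{s+1},\qquad \langle\psi,X_j\psi\rangle=\sum_{s\ge1}\frac{\operatorname{Im}\langle u_s,Bu_{s+1}\rangle}{s+1}.$$
Set
$$\alpha_s=\|Bu_s\|,\qquad\beta_s=\|B^*u_s\|,\qquad\gamma_s=\operatorname{Re}\langle B^*u_{s-1},Bu_{s+1}\rangle .$$
Under the evolution $i\dot\psi=K\psi$,
$$\frac d{dt}\operatorname{Im}\langle u_s,Bu_{s+1}\rangle=\alpha_{s+1}^2-\beta_s^2+\gamma_s-\gamma_{s+1}+\operatorname{Re}\langle u_s,[K',B]u_{s+1}\rangle.\tag{8}$$
We have
$$[K',B]=b_{j-1}T_{j-2}+b_{j+1}T_{j+2},\qquad[B^*,B]=b_{j-1}+b_{j+1}.$$
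By Cauchy–Schwarz, the last term of (8) is at least
$$-\tfrac12(\alpha_s^2-\beta_s^2)-\tfrac12(\alpha_{s+1}^2-\beta_{s+1}^2).$$
So (8) is at least $Y_{s+1}-Y_s$, where $Y_s=\frac12(\alpha_s^2+\beta_s^2)-\gamma_s$.

Since $\gamma_1=0$ and $\beta_1\le\alpha_1$, we have $\langle\psi,F_j\psi\rangle=\alpha_1^2\ge Y_1$. Summation by parts now gives
$$\langle\psi,(F_j+i[K,X_j])\psi\rangle\ge\sum_{s\ge1}\kappa_sY_s,\qquad\kappa_s=\frac1{s(s+1)}.$$
For $s\ge2$ we have $\kappa_s^2=(1-2\kappa_s)\kappa_{s-1}\kappa_{s+1}$. Hence
$$\kappa_s\gamma_s\le\kappa_s\beta_{s-1}\alpha_{s+1}\le\tfrac12\kappa_{s-1}\beta_{s-1}^2+\tfrac12(1-2\kappa_s)\kappa_{s+1}\alpha_{s+1}^2 .$$
In the sum over $s$ the $\beta$ terms cancel, leaving
$$\sum_s\kappa_sY_s\ge\tfrac12\kappa_1\alpha_1^2+\tfrac12\kappa_2\alpha_2^2+\sum_{s\ge2}\kappa_s\kappa_{s+1}\alpha_{s+1}^2\ge\sum_s\kappa_s^2\alpha_s^2 .$$
The last sum is at least $(\ell+1)^{-4}\|G_j\psi\|^2$. Insert this in (7). ∎

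### 3.4 The interaction

Let $P_{x,j}$ project onto the configurations with exactly $j-1$ particles to the right of $I_x$ and at least two particles in $I_x$. Put $Q_{x,j}=Q_xP_{x,j}$. Since $V_x$ changes nothing to the right of $I_x$,
$$Q_x=\sum_jQ_{x,j},\qquad V_x=\sum_jQ_{x,j}V_xQ_{x,j}.\tag{9}$$
For fixed $j$, a configuration lies in the range of $P_{x,j}$ for at most $\ell$ values of $x$, because this requires $x_j\in I_x$.

**Lemma 2.** $\sum_x\|Q_{x,j}\psi\|^2\le C\|B_j\mathbf 1(r_j<\ell)\psi\|^2\le C\|G_j\psi\|^2$.

*Proof.* We may treat each particle number in $I_x$ separately. If $I_x$ holds at least three particles, then $r_j,r_{j+1}<\ell$, and (6) gives the bound.

If it holds exactly two, fix their species, their distance and the configuration outside $I_x$. Then $\psi$ gives a sequence $(\psi_y)$ of length less than $\ell$, and $Q_x$ projects it orthogonally to $((-1)^y)$. The form $\sum|\psi_y+\psi_{y+1}|^2$, summed over consecutive positions inside $I_x$, has the same kernel as this projection. It therefore dominates a constant multiple of the projection. Sum these inequalities and use (5). ∎

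**Lemma 3.** $|\langle\psi,[V,\Pi]\psi\rangle|\le C\lambda\,\mathcal D(\psi)$ *for $\psi\in D(N)$.*

*Proof.* We must bound $\sum_x|\operatorname{Im}\langle V_x\psi,\Pi\psi\rangle|$. For each $x$ we split $\Pi$ into an exterior part, a pair part and a remainder.

*The exterior part.* Factor $\mathcal H=\mathcal H_L\otimes\mathcal H_I\otimes\mathcal H_R$ over the sites to the left of, inside, and to the right of $I_x$. Let $N_I$ and $N_R$ count the particles in the last two factors. Let $\Pi_L$ and $\Pi_R$ be the compressions of $\Pi$ to configurations lying entirely in the left or right half-line, regarded as operators on $\mathcal H_L$ and $\mathcal H_R$. Put
$$\Pi_x^{\rm ext}=\Pi_R+2^{-N_R}2^{-N_I}\Pi_L .$$
This operator is self-adjoint, and only the factor $2^{-N_I}$ can fail to commute with $V_x$. Since $[V_x,2^{-N_I}]=Q_x[V_x,2^{-N_I}]Q_x$,
$$|\operatorname{Im}\langle V_x\psi,\Pi_x^{\rm ext}\psi\rangle|\le C\lambda\sum_j2^{-j}\|Q_{x,j}\psi\|^2.\tag{10}$$

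*The pair part.* Let $L_j=4\operatorname{Im}S_j+2\operatorname{Im}S_{j+1}+X_j$, so that $2^{-j}L_j$ is a sum of terms of $\Pi$. The operator $B_j$ commutes with functions of $r_j$, with $S_j^*$ and with $S_{j+1}$. The remaining commutators are
$$[B_j,S_j]=-b_{j-1}T_j,\qquad[B_j,S_{j+1}^*]=-b_{j+1}T_j .$$
Also, $L_j$ changes $r_j$ by one. Lemma 2 and (6) therefore give
$$\sum_x\|Q_{x,j}L_j\psi\|^2\le C\|B_j\mathbf 1(r_j<\ell)L_j\psi\|^2\le C\|G_j\psi\|^2.\tag{11}$$

*The remainder.* Put
$$R_{x,j}=P_{x,j}\big(2^j(\Pi-\Pi_x^{\rm ext})-L_j\big),\qquad m_j=\mathbf 1(r_j\le\ell)\,(r_{j-1}^{-1}+r_{j+1}^{-1}).$$
Let $\eta$ be a configuration whose particles in $I_x$ are $j,\dots,j+n-1$, where $2\le n\le\ell$. The non-zero entries $R_{x,j}(\eta,\eta')$ come from three sources:

* a hop of particle $j-1$ or $j+n$ into $I_x$;
* the terms $X_k$ with $k=j-1$ or $j+1\le k\le j+n-1$;
* the terms $\operatorname{Im}S_k$ with $j+2\le k\le j+n-1$.

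These entries are bounded by $C$, and $r_j(\eta')\le\ell$ for each of them. We claim that
$$|R_{x,j}(\eta,\eta')|\le C\,m_j(\eta').$$

If $n\ge3$, then $r_{j+1}(\eta')\le\ell$, so $m_j(\eta')\ge1/\ell$. If $n=2$, the third source is absent. A hop into $I_x$ leaves $r_{j-1}(\eta')<\ell$ or $r_{j+1}(\eta')<\ell$, so again $m_j(\eta')\ge1/\ell$. The entries of $X_{j\pm1}$ are bounded by $1/r_{j\pm1}(\eta')$. This proves the claim.

Each row and column of $R_{x,j}$ has at most $C$ non-zero entries, even when all $x$ are counted together. With (6), we obtain
$$\sum_x\|R_{x,j}\psi\|^2\le C\|m_j\psi\|^2\le C\|G_j\psi\|^2.\tag{12}$$

Finally, by (9),
$$|\langle V_x\psi,(\Pi-\Pi_x^{\rm ext})\psi\rangle|\le\lambda\sum_j2^{-j}\|Q_{x,j}\psi\|\big(\|Q_{x,j}L_j\psi\|+\|R_{x,j}\psi\|\big).$$
Add (10) and sum over $x$, using Cauchy–Schwarz, Lemma 2, (11) and (12). ∎

### 3.5 The wave operators

By Lemmas 1 and 3, we can choose $\lambda_\ell$ so small that
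$$\langle\psi,i[H,\Pi]\psi\rangle\ge\tfrac12\varepsilon(\ell+1)^{-4}\mathcal D(\psi).$$
Integrating along the evolution and using $\|\Pi\|\le5$ gives
$$\int_{\mathbb R}\mathcal D(e^{-itH}\psi)\,dt\le20(\ell+1)^4\varepsilon^{-1}\|\psi\|^2.\tag{13}$$
This extends from $D(N)$ to $\mathcal H$ by density. It also holds for $H_0=M+\varepsilon K$.

Let $E_n=\mathbf 1(N\le n)$ and $\Theta(t)=e^{itH}e^{-itH_0}$. Lemma 2 gives $\sum_x\|Q_xE_n\psi\|^2\le C2^n\mathcal D(\psi)$. Moreover, $H_0$ commutes with $N$, and $V_xE_n=E_{n+\ell}V_xE_n$. Differentiating $\Theta$ and applying Cauchy–Schwarz, we obtain
$$|\langle\psi,(\Theta(t)-\Theta(s))E_n\varphi\rangle|^2\le C4^n\int_s^t\mathcal D(e^{-i\tau H}\psi)\,d\tau\int_s^t\mathcal D(e^{-i\tau H_0}\varphi)\,d\tau .$$

Take the supremum over unit vectors $\psi$. By (13), $\Theta(t)E_n\varphi$ converges as $t\to\pm\infty$. Hence $\Theta(t)$ has strong limits $\Theta^\pm$.

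Taking instead the supremum over unit vectors $\varphi$ shows that $E_n\Theta(t)^*\psi$ converges. For $\psi\in D(N)$, (3) gives
$$\|(1-E_n)\Theta(t)^*\psi\|=\|(1-E_n)e^{-itH}\psi\|\le4\|H\psi\|/n$$
uniformly in $t$. So $\Theta(t)^*$ also converges strongly, and $\Theta^\pm$ are unitary.

It remains to treat $H_0$. For $\hat\varphi\in L^2(O_w^\pm)$ put
$$\mathcal A^\pm\varphi=J\sum_{\sigma}\operatorname{sgn}(\sigma)\,\varphi\circ\sigma ,$$
where $\sigma$ runs over the permutations of the coordinates. All dispersions equal $2\cos p$, so the permuted copies of $O_w^\pm$ tile $\mathbb T^N$ up to a null set. Hence $\mathcal A^\pm$ is unitary onto $\mathcal H_w$. It intertwines $H_w^f$ with $H_0$, because antisymmetric functions vanish at coinciding positions.

The terms with $\sigma\ne\mathrm{id}$ have the wrong order of velocities, so $J$ annihilates them as $t\to\pm\infty$. Therefore $W^\pm=\Theta^\pm\mathcal A^\pm$, which is unitary. ∎

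### 3.6 An example with particle production

Take $q=2$, $\mu_1=1$, $\mu_2=\frac32$, $\ell=3$, and
$$V_x=\lambda\,|111\rangle\big(\langle220|+\langle022|\big)+\text{h.c.}$$
This interaction is null. Let $\varphi\in\mathcal H_{111}$ and $\psi\in\mathcal H_{22}$ be smooth wave packets of $H_0$ with distinct velocities. Then
$$\langle\Theta^+\varphi,\Theta^-\psi\rangle=-i\varepsilon\int\langle Ve^{-itH_0}\varphi,\Theta^-e^{-itH_0}\psi\rangle\,dt .$$
The norm of $\lambda^{-1}Ve^{-itH_0}\varphi$ is integrable in $t$, and $\Theta^-\to1$ strongly as $\lambda\to0$ by Cook's estimate. The amplitude therefore equals its Born term plus $o(\lambda)$.

On the energy–momentum shell, the kernel of the Born term is a non-zero constant times
$$\lambda\,(e^{ip_1}-e^{ip_2})(1+e^{i(p_1+p_2)})\prod_{j<k}(e^{-ip'_j}-e^{-ip'_k}).$$
This does not vanish identically there. So two particles scatter into three for all small $\lambda\ne0$.

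## 4. Proof of Theorem 2

On $\mathcal H_{123}$ the operator $M$ is constant. We work with the joint spectrum of $\Phi$ and the total momentum. Put
$$\mathcal E(p)=(E,P)=\Big(\sum_j\omega_j(p_j),\ \sum_jp_j\Big),\qquad Z=\{p:v_1\ge v_2\ge v_3\}.$$

### 4.1 Incoming data with no free outgoing counterpart

**Lemma 4.** *For dispersions $C^1$-close to (2), there is $p\in O_{123}^-$ with $\mathcal E(p)\notin\mathcal E(Z)$.*

*Proof.* By compactness of $\mathbb T^3$, the conclusion is stable under small $C^1$ changes. So we may assume (2). Then
$$v=(\tfrac34\sin2p_1,\ \sin p_2,\ \tfrac14\sin2p_3).$$
On $Z$ we have $-\frac14\le v_2\le\frac34$, so $\cos p_2\neq0$. Put
$$e(v)=\tfrac12\sqrt{\tfrac9{16}-v_1^2}-\sqrt{1-v_2^2}+\tfrac12\sqrt{\tfrac1{16}-v_3^2}.$$
If $\cos p_2>0$, then $E\le e(v)$. If $\cos p_2<0$, then $E\ge-e(v)$.

We maximize $e$ on $Z$. Let $e_a(s)=\frac12\sqrt{a^2-s^2}-\sqrt{1-s^2}$. Then $e_a'(s)=s\,d_a(s)$, where
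$$d_a(s)=(1-s^2)^{-1/2}-\tfrac12(a^2-s^2)^{-1/2}.$$

Suppose $v_2=-s\le0$. Then $|v_3|\ge s$. Since $d_{1/4}<0$, we get $e(v)\le\frac38+e_{1/4}(s)\le-\frac12$.

Suppose $v_2=s\ge0$. Then $e(v)\le e_{3/4}(s)+\frac18$, with equality only at $v=(s,s,0)$. The function $d_{3/4}$ changes sign once, from positive to negative, at $s_*=\sqrt{5/12}$.

The maximum of $e$ on $Z$ is therefore
$$E_*=\frac{1-\sqrt{21}}8\in(-\tfrac12,0),$$
and it is attained only at $v=(s_*,s_*,0)$.

Points of $Z$ with $\cos p_2<0$ have $E\ge-E_*>0$. Hence the points of $Z$ with $E=E_*$ are exactly those with
$$p_2\equiv\arcsin s_*,\qquad2p_1\equiv\pi-\arcsin\tfrac43s_*,\qquad2p_3\equiv\pi\pmod{2\pi}.$$
They all have $P\equiv\delta\pmod\pi$, where
$$\delta=\arcsin s_*-\tfrac12\arcsin\tfrac43s_*=\int_0^{s_*}d_{3/4}(s)\,ds\in(0,\tfrac\pi2).$$

Let $p^*$ be such a point. Then $-p^*$ has energy $E_*$ and total momentum $-\delta\not\equiv\delta\pmod\pi$. So $\mathcal E(-p^*)$ lies outside the compact set $\mathcal E(Z)$. The velocities at $-p^*$ are $(-s_*,-s_*,0)$. Increasing its second momentum slightly gives the required point of $O_{123}^-$. ∎

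The map $\mathcal E$ is a submersion on $O_{123}^-$, because the velocities there are distinct. Choose a neighbourhood $U\subset O^-_{123}$ of the point in Lemma 4 on which $\mathcal E$ is equivalent to a projection $O\times(0,1)\to O$. We take the open set $O\subset\mathbb R\times\mathbb T$ disjoint from $\mathcal E(Z)$. Then
$$\mathcal K=W^-L^2(U)\cong L^2\big(O;L^2(0,1)\big)$$
is invariant and has Lebesgue joint spectrum of infinite multiplicity over $O$.

### 4.2 The outgoing channels

Only the four splittings of the word $123$ in (1) can overlap with $\mathcal K$.

**Three free particles.** These states have joint spectrum in $\mathcal E(Z)$, so they are orthogonal to $\mathcal K$.

**One cluster.** Vectors in $\mathcal B_{123}$ have pure point energy spectrum at each total momentum. Their joint spectral measures are singular with respect to $dE\,dP$, so they are also orthogonal to $\mathcal K$.

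**Two clusters, for $\Phi_*$.** At total momentum $P'$, the pair $12$ is described by the Toeplitz operator on $\ell^2(\mathbb N)$ with symbol $k\mapsto\omega_1(k)+\omega_2(P'-k)$. This symbol is non-constant for every $P'$. A Toeplitz operator with a bounded, real, non-constant symbol has no eigenvalues (Hartman–Wintner [16]).

Hence $\mathcal B_{12}=0$, and likewise $\mathcal B_{23}=0$. This proves the second assertion of Theorem 2.

**Two clusters, in general.** We show that $\mathcal B_{12}\otimes\mathcal H_3$ has finite joint spectral multiplicity outside a Lebesgue null set. The same proof applies to $\mathcal H_1\otimes\mathcal B_{23}$.

The pair fibre is now a band matrix whose entries are trigonometric polynomials in $P'$. Outside a fixed finite block it is Toeplitz with the symbol above. For dispersions close to (2), this symbol is still non-constant for every $P'$. Beyond a fixed index, every eigenvector therefore satisfies a non-trivial constant-coefficient recurrence of bounded order. In particular, the eigenspaces have bounded dimension.

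Let $\Sigma$ be the set of pairs $(P',z)$ for which $z$ is an eigenvalue. Then $(P',z)\in\Sigma$ exactly when there is a non-zero sequence with two properties:

* beyond a fixed index, it is annihilated by some monic polynomial in the shift, of fixed degree, with all roots in the open unit disc;
* it satisfies the first $n_0$ rows of the eigenvalue equation, where $n_0$ is fixed and large.

Indeed, the residual of the eigenvalue equation is annihilated by the same polynomial beyond a fixed index, so finitely many rows suffice.

These conditions involve finitely many real variables. By the Tarski–Seidenberg theorem, $\Sigma$ is semialgebraic in $(e^{iP'},z)$. Its sections at fixed $P'$ are countable, so $\dim\Sigma\le1$. The semialgebraic map
$$\Sigma\times\mathbb T\to\mathbb R\times\mathbb T,\qquad(P',z,p)\mapsto(z+\omega_3(p),\,P'+p)$$
has a domain of dimension at most two. Its fibres are therefore finite outside a set of dimension at most one. This proves the claim about multiplicity.

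For each of the two channels, the limit (1) defines a contraction on the closed invariant subspace where it exists, and it intertwines the joint spectral measures. Its adjoint, restricted to $\mathcal K$, thus acts fibrewise over $O$. Almost everywhere it maps an infinite-dimensional space into a finite-dimensional one.

The common kernel of the two adjoints in $\mathcal K$ is therefore infinite-dimensional. It is invariant and orthogonal to $\mathcal H^{\rm out}$. ∎

The captured states have absolutely continuous energy spectrum in almost every momentum fibre. By the Riemann–Lebesgue lemma, $x_1-x_3\to\infty$ in probability. The three particles spread without bound, yet never resolve into independent clusters.

## 5. Proof of Theorem 3

We rescale time and replace $H$ by $\Phi_*$. Let $\mathsf T(\sigma)$ be the compression to $\ell^2(\mathbb N^2)$ of the Fourier multiplier $\sigma(k_1,k_2)$. In the gap variables $r=(r_1,r_2)$, the fibre of $\Phi_*$ on $\mathcal H_{123}$ at total momentum $P$ is $\mathsf T=\mathsf T(h)$, where
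$$h(k)=\omega_1(k_1)+\omega_2(P-k_1+k_2)+\omega_3(-k_2).$$
Write $\psi_t=e^{-it\mathsf T}\psi$. We call $r_1=1$ and $r_2=1$ the *walls*, and put $\chi=\mathbf 1(\min(r_1,r_2)\le10)$.

For symbols of degree at most two in each variable, $\mathsf T(\sigma)\mathsf T(\sigma')-\mathsf T(\sigma\sigma')$ has the form $\chi A\chi$ with $A$ bounded. Also $i[\mathsf T(\sigma),r_j]=\mathsf T(\partial_j\sigma)$.

### 5.1 Time spent at the walls

**Lemma 5.** *(a) If $\varphi_n\to0$ weakly and $\|(\mathsf T-E)\varphi_n\|\to0$, then $\|\chi\varphi_n\|\to0$.*

*(b) If $\psi$ lies in the continuous subspace of $\mathsf T$, then $\tau^{-1}\int_0^\tau\|\chi\psi_t\|^2dt\to0$.*

*Proof.* (a) Let $\theta$ be a smooth function of $r_1/(r_1+r_2)$, equal to $1$ near $0$ and to $0$ near $1$. Let $\mathsf T'$ be the compression of $h$ to the half-plane $r_1\ge1$. The operator $\mathsf T'\theta-\theta\mathsf T$ is compact, so $(\mathsf T'-E)\theta\varphi_n\to0$.

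Now $\mathsf T'$ is a direct integral over $k_2$ of Toeplitz operators $\mathsf T'(k_2)$, which have no eigenvalues [16]. Put $f_\eta(s)=(1-|s-E|/\eta)_+$. The norms $\|\mathbf 1(r_1\le10)f_\eta(\mathsf T'(k_2))\|$ are continuous in $k_2$ and decrease to $0$ as $\eta\downarrow0$. By Dini's theorem the convergence is uniform.

Hence $\mathbf 1(r_1\le10)\theta\varphi_n\to0$. Since $\mathbf 1(r_1\le10)(1-\theta)$ has finite rank, we may omit $\theta$. The other wall is treated in the same way.

(b) Fix $\eta>0$. By (a), every $E$ has an open neighbourhood $I$ such that $\chi\mathbf 1_I(\mathsf T)$ has essential norm at most $\eta$. Approximate $\psi$ by a finite sum of vectors $\psi^m$ with spectra in disjoint compact intervals, each contained in such an $I$. The cross terms in $\|\chi\sum_m\psi^m_t\|^2$ have time average zero. By the RAGE theorem, each diagonal term has limiting average at most $\eta^2\|\psi^m\|^2$. Let $\eta\to0$. ∎

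### 5.2 A virial estimate at each velocity

This is a Mourre-type argument. The choice at $y=0$ below was suggested by the theory of internal-wave attractors [17].

For $y\in[0,\infty)^2$ define a vector field $\alpha(k)$ by
$$\alpha=\begin{cases}(\sin2k_1,\sin2k_2),&y=0,\\(\partial_1h,0),&y_1=0<y_2,\\(0,\partial_2h),&y_2=0<y_1,\\\nabla h-y,&y_1,y_2>0.\end{cases}$$
Put $\sigma_y=\alpha\cdot(\nabla h-y)$.

Take $P=-\pi/2$, and write $c_j=\cos2k_j$ and $s_j=\sin2k_j$. Then
$$h=\sin(k_1-k_2)-\tfrac38c_1-\tfrac18c_2.$$
On $\{h=0\}$ we have $|\sin(k_1-k_2)|\le\frac12$, so $|\cos(k_1-k_2)|>\frac34$. Hence $\partial_1h$ and $\partial_2h$ are non-zero and have opposite signs there.

The identity $(s_1-s_2)\cos(k_1-k_2)=(c_1+c_2)\sin(k_1-k_2)$ gives
$$\sigma_0=\tfrac12(1+c_1c_2)+\tfrac38s_1^2+\tfrac18s_2^2\quad\text{on }\{h=0\}.$$
This is positive, because $c_1c_2=-1$ would force $|\sin(k_1-k_2)|=1$.

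Every $\sigma_y$ is bounded below by the minimum of $\sigma_0$, $(\partial_1h)^2$, $(\partial_2h)^2$ and $\operatorname{dist}(\nabla h,[0,\infty)^2)^2$. This minimum is continuous, and it is positive on $\{h=0\}$. So there are $c,C_0>0$ and an interval $\mathcal P$ around $-\pi/2$ such that
$$\sigma_y+C_0h^2\ge2c\qquad\text{for all }k,\ y\text{ and }P\in\mathcal P.$$
Let $\Delta=\{E:C_0E^2\le c\}$. For $P\in\mathcal P$ and $\varphi$ with spectrum in $\Delta$, it follows that
$$\langle\varphi,\mathsf T(\sigma_y)\varphi\rangle\ge c\|\varphi\|^2-C\|\chi\varphi\|^2.\tag{14}$$

**Lemma 6.** *For each $y\in[0,\infty)^2$ there are $\rho,C>0$ with the following property. Let $\psi$ have spectrum in $\Delta$, either in one fibre $P\in\mathcal P$ or in the direct integral over $\mathcal P$. If $\mathbf 1(|r/t-y|>\rho)\psi_t\to0$, then*
$$\|\psi\|^2\le C\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\|\chi\psi_t\|^2dt.$$

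*Proof.* Take $5\rho$ smaller than every positive coordinate of $y$. Let $\zeta=\zeta(r/t)$ be a smooth cutoff, equal to $1$ for $|r/t-y|\le2\rho$ and to $0$ for $|r/t-y|\ge3\rho$. Put
$$A(t)=\sum_j\operatorname{Re}\big((r_j-y_jt)\mathsf T(\alpha_j)\big),\qquad a(t)=\langle\zeta\psi_t,A(t)\zeta\psi_t\rangle .$$
Then $|a(t)|\le C_y\rho t\|\psi\|^2$, with $C_y$ independent of $\rho$. Moreover,
$$\partial_tA+i[\mathsf T,A]=\sum_j\operatorname{Re}\big(\mathsf T(\partial_jh-y_j)\mathsf T(\alpha_j)+(r_j-y_jt)\,i[\mathsf T,\mathsf T(\alpha_j)]\big).$$
This equals $\mathsf T(\sigma_y)$ plus terms supported at the walls. For large $t$, these terms are uniformly bounded on the support of $\zeta$:

* If $y=0$, the commutator $[\mathsf T,\mathsf T(\sin2k_j)]$ is supported at bounded $r_j$.
* If $y_1=0<y_2$, only $j=1$ occurs, and $\zeta$ meets only the wall where $r_1$ is bounded. The case $y_2=0<y_1$ is symmetric.
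* If $y$ is interior, $\zeta$ meets neither wall.

The Heisenberg derivative of $\zeta$ is $O(1/t)$ and is supported where $\rho<|r/t-y|<4\rho$. By hypothesis it contributes $o(1)$ to $a'(t)$, and $\zeta\psi_t-\psi_t\to0$. So (14) gives
$$a'(t)\ge c\|\psi\|^2-C\|\chi\psi_t\|^2-o(1).$$
Integrate, and choose $\rho<c/(2C_y)$. ∎

### 5.3 Conclusion

Let $P\in\mathcal P$. An eigenvector $\varphi$ with eigenvalue in $\Delta$ satisfies the hypothesis of Lemma 6 with $y=0$, so $\|\varphi\|\le C\|\chi\varphi\|$. By Lemma 5(a), there are only finitely many orthonormal such eigenvectors.

On the other hand, wave packets far from the walls show that the spectrum of $\mathsf T$ contains the range of $h$, and hence a neighbourhood of $0$. So the continuous subspace of $\mathsf T$ over $\Delta$ is non-zero. Let $\mathcal C\neq0$ be the direct integral of these subspaces over $\mathcal P$. Lemma 5(b) holds on $\mathcal C$ by dominated convergence.

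Suppose that all the counters in Theorem 3 converge strongly on $\mathcal H_{123}$. Taking products and uniform limits, we find that
$$\Gamma(F)=\operatorname*{s-lim}_{t\to\infty}e^{it\Phi_*}F(x_1/t,x_2/t,x_3/t)e^{-it\Phi_*}$$
exists for every $F\in C_0(\mathbb R^3)$. It commutes with $\Phi_*$ and with translations, so it preserves $\mathcal C$. The velocities $i[\Phi_*,x_j]$ are bounded, so $\Gamma(F_n)\to1$ strongly for cutoffs $F_n\uparrow1$.

By a partition of unity, there are $\psi\in\mathcal C$ and $F$ such that $\psi'=\Gamma(F)\psi\neq0$ and the gap coordinates on the support of $F$ lie in one of the balls $|\cdot-y|<\rho$ of Lemma 6. Since $\psi'_t-F(x/t)\psi_t\to0$, that lemma applies to $\psi'$. Together with Lemma 5(b) it gives $\psi'=0$, a contradiction. ∎

## 6. Scope

Theorem 1 is one-dimensional, and it does not cover pair interactions that violate the null condition. The counterexample uses the fact that particles cannot pass one another. It is stable among order-preserving interactions, and I do not claim stability under all perturbations. Completeness for generic interactions remains open, as does completeness for particles that disperse in two or more dimensions. By Theorem 2, any proof must use more than the gap, locality, weak coupling and non-constant analytic dispersion assumed in [1].

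## References

1. D. A. Yarotsky, *Quasi-particles in weak perturbations of non-interacting quantum lattice systems*, arXiv preprint (2004).
2. S. Bachmann, W. Dybalski, P. Naaijkens, *Lieb–Robinson bounds, Arveson spectrum and Haag–Ruelle scattering theory for gapped quantum spin systems*, arXiv:1412.2970.
3. I. M. Sigal, A. Soffer, Ann. of Math. 126 (1987); G. M. Graf, Commun. Math. Phys. 132 (1990).
4. G. M. Graf, D. Schenker, Ann. Inst. H. Poincaré Phys. Théor. 67 (1997); F. Auil, J. C. A. Barata, Ann. Henri Poincaré 2 (2001).
5. T. Spencer, F. Zirilli, Commun. Math. Phys. 49 (1976); M. Combescure, F. Dunlop, Commun. Math. Phys. 85 (1982).
6. M. Breeling, A. Soffer, *Three-body dispersive scattering*, arXiv:1901.09438.
7. D. Babbitt, L. Thomas, Commun. Math. Phys. 54 (1977) and J. Math. Phys. 19 (1978); G. Lechner, Commun. Math. Phys. 277 (2008).
8. R. J. Iorio, M. O'Carroll, Commun. Math. Phys. 27 (1972).
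9. D. D. Botvich, V. A. Malyshev, Commun. Math. Phys. 91 (1983) and Math. USSR-Izv. 36 (1991); J. Dereziński, C. Gérard, Rev. Math. Phys. 11 (1999).
10. W. Dybalski, *Asymptotic observables in gapped quantum spin systems*, arXiv:1608.08750.
11. J. Kruse, *Mourre theory and asymptotic observables in local relativistic quantum field theory*, arXiv:2311.18680.
12. D. Yafaev, *New channels of scattering for three-body quantum systems with long-range potentials*, Duke Math. J. 82 (1996).
13. M. Reed, B. Simon, *Methods of Modern Mathematical Physics IV*, Section XIII.7.
14. R. Lavine, *Completeness of the wave operators in the repulsive N-body problem*, J. Math. Phys. 14 (1973).
15. F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).
16. P. Hartman, A. Wintner, *The spectra of Toeplitz's matrices*, Amer. J. Math. 76 (1954).
17. Y. Colin de Verdière, L. Saint-Raymond, *Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0*, Comm. Pure Appl. Math. 73 (2020).
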